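\documentclass[11pt]{amsart}
\usepackage{amssymb, enumerate}

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Rmk}[equation]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Distinct class numbers of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show unconditionally that at least $\exp((\log H)^c)$ of the integers up to $H$ are class numbers of number fields, where $c>0$ is an absolute constant. The known results on imaginary quadratic fields give a power of $\log H$. Our fields are CM fields, built from real-rooted polynomials with prescribed values and local conditions.
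\end{abstract}

\maketitle

\section{Introduction}
For a positive integer $h$, let $\mathcal F(h)$ be the number of imaginary quadratic fields with class number $h$. Soundararajan \cite{So} conjectured that $h/\log h\ll \mathcal F(h)\ll h\log h$, and he found the average order of $\mathcal F(h)$. With the error term due to Lamzouri \cite{La}, his formula reads
$$
\sum_{h\le H}\mathcal F(h)=\frac{3\zeta(2)}{\zeta(3)}H^2+O\left(\frac{H^2(\log\log H)^3}{\log H}\right).
$$
Each single term is bounded by the error term. Hence $(H/2,H]$ contains $\gg \log H/(\log\log H)^3$ class numbers, and $[1,H]$ contains $\gg(\log H)^2/(\log\log H)^3$ of them. As explained in \cite{La}, a saving of one logarithm is the limit of the method, which rests on the complex moments of $L(1,\chi)$.

For a number field $K$ of any degree, let $h_K$ be its class number and $D_K$ its discriminant. It is an open problem whether every positive integer is of the form $h_K$. Let
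$$
\mathcal N(H)=\#\{h\le H:\ h=h_K\text{ for some number field }K\}.
$$
We know of no lower bound for $\mathcal N(H)$ in the literature which exceeds every power of $\log H$. Our main theorem is

\begin{Thm}\label{main}
There is an absolute constant $c>0$ such that for all sufficiently large $H$,
$$
\mathcal N(H)\ge \exp\big((\log H)^c\big).
$$
The same bound holds if only CM fields containing $\sqrt{-1}$ are allowed.
\end{Thm}

This falls short of the expected $\mathcal N(H)=\lfloor H\rfloor$, which we do not prove. Our $c$ is small, and the degrees of our fields grow with $H$.

We tell class numbers apart by their prime factors. An integer up to $H$ has $O(\log H)$ prime factors. So it is enough to make $h_K\le H$ divisible by $k$ primes chosen freely from a set much larger than $\log H$, where $k$ is a power of $\log H$. In the classical constructions of Nagell \cite{Na} and Yamamoto \cite{Ya}, a class of order $\ell$ requires $\log|D_K|\gg\ell$, which is too large. Flynn \cite{Fl} and Lepr\'evost \cite{Le} found rational torsion points on hyperelliptic Jacobians whose order is quadratic in the genus, and such points can be pulled back to ideal classes of quadratic fields (see Gillibert and Levin \cite{GL}). But the compositum of $k$ such fields has degree $2^k$. In Proposition \ref{divisible} we treat $k$ primes at a cost which is polynomial in $k$.

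We take $K=\Q(i,\tau,\theta)$, where $\tau$ and $\theta$ are totally real, and we obtain relations in the class group from the elements $(\theta-a)/(\theta-\bar a)$, for $a$ in a finite set $\cA\subset\Q(i,\tau)$. The polynomials of $\tau$ and $\theta$ are produced by the patching method of Fekete and Szeg\H o \cite{FS}, Robinson \cite{Ro} and Rumely \cite{Ru}, together with a device of van Bommel, Costa, Li, Poonen and Smith \cite{BCLPS}. The difficulty lies at the primes where points of $\cA$ collide by accident, since they bring unknown ideals into the relations. Proposition \ref{base} chooses $\tau$ so that these primes do no harm.

\section{Real-rooted polynomials with prescribed values}

Let $\cA\subset\mathbb C$ be a set of $r\ge2$ points which is stable under complex conjugation. Put $\cA^+=\{a\in\cA:\im a\ge0\}$ and $b^*=\bar b-2i$. Let $R\ge10$ be an integer and $0<\eta\le1$. We say that $\cA$ is \emph{$(R,\eta)$-separated} if every $a\in\cA$ satisfies $|a|+2\le R/2$, every non-real $a\in\cA$ satisfies $|\im a|\ge1$, and
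$$
\prod_{b\in\cA^+,\,b\ne a}\left|\frac{a-b}{a-b^*}\right|\ge\eta\qquad\text{for all }a\in\cA^+.
$$

\begin{Rmk}\label{sep}
We have $|a-b^*|^2=|a-b|^2+4(\im a+1)(\im b+1)$. Suppose that the points of $\cA$ have imaginary parts $O(1)$, that each vertical strip of width $1$ contains $O(1)$ of them, and that their mutual distances are at least $1/d$, where $d\ge2$. Then the product above is at least $d^{-O(1)}$.
\end{Rmk}

Now let $F$ be a totally real field. We extend each embedding $\sigma:F\to\R$ to $F(i)$ by $\sigma(i)=i$. Let $\Theta\ge1$ be such that every point of $\R^{[F:\Q]}$ is within $\Theta$ of the lattice $\cO_F$ in the maximum norm. Let $\cA\subset F(i)$ be a set of $r$ points such that $\sigma\cA$ is $(R,\eta)$-separated for every $\sigma$. Put
$$
A(x)=\prod_{a\in\cA}(x-a),\qquad p_m(x)=x^{m-r\lfloor m/r\rfloor}A(x)^{\lfloor m/r\rfloor}.
$$
Then $p_m\in F[x]$ is monic of degree $m$, and $p_r,\dots,p_n$ form a basis of the polynomials of degree $\le n$ which vanish on $\cA$.

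\begin{Prop}\label{patch}
Let $\Lambda\ge r\log 2R$, $N=\lceil 100r\Lambda/\eta\rceil$, $n\ge4r^2RN$ and $T>0$. Let $V_a\in\Q(i)^\times$, $a\in\cA$, satisfy $V_{\bar a}=\overline{V_a}$ and
\begin{equation}\label{values}
\left|\log\frac{|V_a|}{T|\sigma a+iR|^n}\right|\le\Lambda\qquad\text{whenever }\im\sigma a\ge0.
\end{equation}
Let $Q_r,\dots,Q_n$ be positive integers with
\begin{equation}\label{moduli}
\Theta Q_m(4R)^m\le e^{-N}TR^n.
\end{equation}
Then for every $f_0\in F[x]$ of degree $\le n$ with $f_0(a)=V_a$ on $\cA$, there is a polynomial
$$
f=f_0+\sum_{m=r}^nQ_m\omega_mp_m,\qquad\omega_m\in\cO_F,
$$
with the following property. For every $\sigma$, the polynomial $\sigma f$ has degree $n$ and leading coefficient in $[T,3T]$, and its roots are real, lie in $[-3nR,3nR]$, and are at distance at least $1/n$ from $\sigma\cA$.
\end{Prop}

\begin{proof}
First, we fix $\sigma$, omit it from the notation, and solve the problem over $\R$. As in \cite[\S\S3--4]{BCLPS}, we use the real part of a polynomial without zeros in a half-plane, and we adjust its values by a high power of a function close to $1$.

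Let $\Omega=\{\im z\ge-1\}$ and $\xi(z)=(z-iR)/(z+iR)$. Since $|\xi(z)|^2=1-4R\im z/|z+iR|^2$, we have $|\xi(z)|^2\le1+5/R$ on $\Omega$, and $|\xi(b^*)|^2\ge1+6.4/R$ for $b\in\cA^+$. Hence $|\xi(z)/\xi(b^*)|^{3rR}\le e^{-1.2r}\le1/(2r)$ on $\Omega$. For $a\in\cA^+$, let
$$
\psi_a(z)=\frac{a+iR}{z+iR}\prod_{b\in\cA^+,\,b\ne a}\frac{z-b}{z-b^*}\left(1-\Big(\frac{\xi(z)}{\xi(b^*)}\Big)^{3rR}\right).
$$
Its only pole is at $-iR$, of order at most $3r^2R$. It vanishes at the other points of $\cA^+$, and $|\psi_a(a)|\ge\eta/2$. On $\Omega$ we have $|z-b|\le|z-b^*|$, so that $|\psi_a(z)|\le3R/|z+iR|$.

Let
$$
G_0(z)=T(z+iR)^n\prod_{b\in\cA,\ \im b>0}\frac{z-\bar b}{z+iR}.
$$
Put $V_a'=V_a/2$ if $a$ is real, and $V_a'=V_a$ otherwise. At $z=a\in\cA^+$, each factor of the product has modulus between $1/(2R)$ and $1$. So by (\ref{values}), $V_a'/G_0(a)=e^{\lambda_a}$ with $|\lambda_a|\le3\Lambda$. Define
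$$
\psi=\sum_{a\in\cA^+}(e^{\lambda_a/N}-1)\frac{\psi_a}{\psi_a(a)},\qquad G=G_0\,(1+\psi)^N.
$$
On $\Omega$ we have
$$
|\psi(z)|\le r\cdot\frac{4\Lambda}{N}\cdot\frac2\eta\cdot\frac{3R}{|z+iR|}\le\frac{R}{4|z+iR|}<1.
$$
Since $n-r\ge3r^2RN$, $G$ is a polynomial of degree $n$ with leading coefficient $T$, and its zeros satisfy $\im z\le-1$. Moreover $G(a)=V_a'$ on $\cA^+$, and $G(\bar a)=0$ if $a\in\cA$ and $\im a>0$. Hence the real polynomial $f^*(z)=G(z)+\overline{G(\bar z)}$ takes the values $V_a$ on $\cA$. For real $x$,
$$
|G(x)|\ge(3/4)^N(2R)^{-r}T|x+iR|^n\ge e^{-N}T|x+iR|^n.
$$

Let $p$ be a real polynomial of degree $\le n$ with
\begin{equation}\label{tolerance}
|p(x)|\le\tfrac12e^{-N}T|x+iR|^n\qquad(x\in\R).
\end{equation}
We claim that $f^*+p$ has the stated property. Its coefficient of $x^n$ is within $T/2$ of $2T$. Write $G(x)=|G(x)|e^{i\vartheta(x)}$, where $\vartheta$ decreases from $n\pi$ to $0$ on $\R$ and $|\vartheta'|\le n$. Then $f^*=2|G|\cos\vartheta$ and $|p|\le|G|/2$. So $f^*+p$ alternates in sign at $-\infty$, at the $n-1$ points where $\vartheta\in\pi\Z$, and at $+\infty$. Therefore it has $n$ real roots. At a root, $|\cos\vartheta|\le1/4$, so $\vartheta$ is at distance more than $1$ from $\pi\Z$. At a real point of $\cA$, $\vartheta\in\pi\Z$. Hence the roots are at distance at least $1/n$ from $\cA$. If $|x|>3nR$, the argument of $G(x)/x^n$ is at most $2nR/|x|+2N|\psi(x)|<1$ in absolute value, so $x$ is not a root. This proves the claim.

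Next, we let $\sigma$ vary, and write $f_\sigma^*$ for the polynomial just constructed. There are real numbers $t_{m,\sigma}$ with $f_\sigma^*-\sigma f_0=\sum_{m=r}^nt_{m,\sigma}\,\sigma p_m$. Choose $\omega_m\in\cO_F$ with $|Q_m\sigma\omega_m-t_{m,\sigma}|\le\Theta Q_m$ for all $\sigma$. For real $x$,
$$
|\sigma p_m(x)|\le(2|x+iR|)^m\le2^mR^{m-n}|x+iR|^n.
$$
By (\ref{moduli}) and $\sum_{m\ge2}2^{-m}=1/2$, the polynomial $p=\sigma f-f_\sigma^*$ satisfies (\ref{tolerance}).
\end{proof}

From now on, $v$ denotes a non-archimedean valuation of $\overline\Q$, and $|\cdot|_v$ is a corresponding absolute value. For a polynomial $g$, $v(g)$ is the least valuation of its coefficients.

\begin{Rmk}\label{Hermite}
Given positive integers $n_a$, $a\in\cA$, let $g$ be the polynomial of degree $<\sum n_a$ with $g\equiv V_a\bmod(x-a)^{n_a}$ for all $a$. Then $g=\sum_aV_aB_aC_a$, where $B_a=\prod_{a'\ne a}(x-a')^{n_{a'}}$ and $C_a$ is the Taylor polynomial of $1/B_a$ at $a$ of degree $<n_a$. Hence, if the points are integral at $v$ and $v(a-a')\le\beta$ for $a\ne a'$, then
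$$
v(g)\ge\min_av(V_a)-\beta\sum_an_a.
$$
\end{Rmk}

\section{A totally real field with local conditions}

Let $\delta>0$ be a small absolute constant, let $Y$ be large, and put $X=Y^\delta$. Let $\ell_1,\dots,\ell_k$ be distinct primes in $(Y,2Y]$, where $1\le k\le X$, and let $L=\ell_1\cdots\ell_k$. We write $X^{O(1)}$ for a quantity bounded by a fixed power of $X$. All implied constants are absolute, and in particular they do not depend on $\delta$. We may therefore choose $\delta$ at the end so that each $X^{O(1)}$ below is less than $Y^{1/100}$. Note that $\log L=X^{O(1)}$.

Let $J=26$, $y=J!$ and $r=2kJ$. We use the following sets of Gaussian integers:
$$
\cB=\{y(j\pm i):1\le j\le k\},\qquad S=\Big\{\frac{b-b'}{t}:\ b,b'\in\cB,\ 1\le t<J\Big\}.
$$
For a totally real $\tau\notin S$, let
$$
\cA_\tau=\{b+t\tau:\ b\in\cB,\ 0\le t<J\}.
$$
For $a=b+t\tau$ and $a'=b'+t'\tau$, we have
\begin{equation}\label{difference}
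a-a'=\begin{cases}b-b'\in S,&\text{if }t=t',\\ (t-t')(\tau-s)\text{ for some }s\in S,&\text{if }t\ne t'.\end{cases}
\end{equation}
So $\cA_\tau$ has $r$ points. Put $\rho_v=\max(1,|\tau|_v)$, and let $\|\sum c_mx^m\|_v=\max_m|c_m|_v\rho_v^m$ be the Gauss norm on the disc of radius $\rho_v$. This disc contains $\cA_\tau$.

\begin{Prop}\label{base}
There are positive integers $P,D,d,w$ and a totally real number $\tau$ of degree $\le d$ such that $d,w,\log P,\log D$ are $X^{O(1)}$, $D\tau$ is an algebraic integer, $P\equiv-1\bmod L$, $(D,PL)=1$, and the following hold.
\begin{enumerate}
\item The conjugates of $\tau$ have absolute value $X^{O(1)}$ and are at distance at least $1/d$ from $S$.
\item If $v\mid P$, then $v(\tau)=v(P)/d$, and the points of $\cB$ are distinct modulo $v$.
\item If $v\mid L$, then the points of $\cA_\tau$ are integral and distinct modulo $v$.
\item Let $\Phi\in\Q(\tau)[x]$ be the polynomial of degree $<r$ with $\Phi(b+t\tau)=P^{2wt}$ on $\cA_\tau$. Then $\|\Phi\|_v\le1$ for every $v\nmid P$.
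\end{enumerate}
\end{Prop}

The point is (4). It holds because the numbers $\tau-s$ are arranged to divide $P^{2w}-1$.

\begin{proof}
Let $r_1=|S|$ and $A_1=\prod_{s\in S}(x-s)$. Since $0,\pm2yi\in S$, we have $r_1\ge3$. By Remark \ref{sep}, $S$ is $(R_1,\eta_1)$-separated with $R_1\ll k$ and $\eta_1\gg1$. Let $\Delta$ be the product of $|s-s'|^2$ over all pairs of distinct points of $S$. It is divisible by $J!$ and by every nonzero $s\in S$. Also $\log\Delta=X^{O(1)}$, and $(\Delta,L)=1$ because the prime factors of $\Delta$ are $O(k^2)$.

Let $u=\lceil10rr_1\log2R_1\rceil$. Choose a positive multiple $U\le L\Delta^u$ of $\Delta^u$ with $U\equiv-2\bmod L$, and put
$$
P=U+1,\qquad\Lambda_1=2\log U,\qquad N_1=\lceil100r_1\Lambda_1/\eta_1\rceil.
$$
Choose an integer $\nu=X^{O(1)}$ such that $\nu\ge10r$ and $d=\nu r_1\ge4r_1^2R_1N_1$. Put $c_0=P$, and $c_s=s^d$ for $0\ne s\in S$. For $s\in S^+$, we have $1\le|c_s|\le|s+iR_1|^d$. Let $\kappa_s=\kappa_{\bar s}$ be the least integer with $|c_s|U^{2\kappa_s}\ge|s+iR_1|^d$. Then
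\begin{equation}\label{kappa}
0\le\kappa_s\le1+\frac{d\log2R_1}{2\log U}\le d.
\end{equation}
Put $Q=PLU^{4d}$. Choose an odd prime $w=X^{O(1)}$, not dividing $U$, such that
$$
W_0=\frac{P^w-1}{P-1}\ge4^de^{N_1}Q.
$$
Since $W_0\equiv1\bmod PL$ and $W_0\equiv w\bmod U$, it is prime to $PLU$. Let
$$
T=W_0\Delta^d,\qquad V_s=Tc_sU^{2\kappa_s}\quad(s\in S).
$$
Then (\ref{values}) and (\ref{moduli}) hold with $F=\Q$, $\Theta=1$, $\cA=S$, $n=d$ and $Q_m=Q$.

Let $g$ be the polynomial of degree $<d$ with $g\equiv V_s\bmod(x-s)^\nu$ for all $s$. Since $\Delta^d\mid V_s$, Remark \ref{Hermite} gives $g\in\Z[x]$. We have $V_s\equiv Ts^d\bmod P$ for all $s$, and $(\Delta,P)=1$. Hence $A_1$ divides $Tx^d-g$ modulo $P$. So there is $q\in\Z[x]$ of degree $\le d-r_1$ with
$$
g+A_1q\equiv Tx^d\bmod P,\qquad q\equiv A_1^{\nu-1}\bmod LU^{4d}.
$$
We apply Proposition \ref{patch} to $f_0=g+A_1q$. We obtain a real-rooted $\varphi\in\Z[x]$ of degree $d$ such that
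\begin{equation}\label{phi}
\varphi(s)=V_s,\qquad\varphi\equiv Tx^d\bmod P,\qquad\varphi\in g+A_1^\nu+LU^{4d}A_1\Z[x].
\end{equation}
Let $\tau$ be any root of $\varphi$, and let $D\le3T$ be the leading coefficient. Then $D$ is prime to $PLU$, and (1) holds.

If $v\mid P$, the non-leading coefficients of $\varphi$ are divisible by $P$, and $v(\varphi(0))=v(P)$. So $v(\tau)=v(P)/d$ by the Newton polygon. Since $\Delta$ is a unit at $v$, (2) follows. If $v\mid L$, then $\tau$ is integral, and $\tau-s$ divides the unit $\varphi(s)$. So (3) follows from (\ref{difference}).

It remains to prove (4). First, suppose $v\mid U$. Then $\tau$ is integral. If $v(\tau-s)>0$, then by (\ref{phi}),
$$
v(V_s)\ge\min\{\nu\,v(\tau-s),\ v(U^{4d})+v(\tau-s)\}.
$$
On the other hand, $v(V_s)\le2d\,v(\Delta)+2\kappa_sv(U)\le v(U^{4d})$. Hence $v(\tau-s)\le v(V_s)/\nu$. We have $v(\Delta)\le v(U)/u$ and $\log U\ge u$. So by (\ref{difference}) and (\ref{kappa}), distinct points of $\cA_\tau$ satisfy
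$$
v(a-a')\le\left(\frac{2r_1+1}{u}+\frac2\nu+\frac{r_1\log2R_1}{u}\right)v(U)\le\frac{v(U)}r.
$$
The values of $\Phi-1$ on $\cA_\tau$ are divisible by $U$. Therefore $\Phi$ is integral by Lagrange's formula.

Next, suppose $v\nmid PU$, so that $\Delta$ is a unit. We use the following fact. Suppose that a function on a finite set of $v$-integral points is given on each residue class by a $v$-integral polynomial. Then its Lagrange interpolant is $v$-integral. Indeed, the monic polynomials whose zero sets are the various classes are pairwise comaximal, so the Chinese remainder theorem applies.

If $|\tau|_v>1$, the points $(b+t\tau)/\tau$ are integral, and two of them are congruent exactly when they have the same $t$. So $\Phi(\tau x)$ is constant on each residue class. Hence it is integral, that is, $\|\Phi\|_v\le1$.

If $|\tau|_v\le1$, then $\tau$ is congruent to at most one $s\in S$. If there is no such $s$, the points of $\cA_\tau$ are distinct modulo $v$, and we are done. Otherwise, let $a_0=b_0+t_0\tau\in\cA_\tau$. By (\ref{difference}), every $a=b+t\tau$ congruent to $a_0$ satisfies $\chi(a)=t$, where
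$$
\chi(x)=t_0+\frac{x-a_0}{\tau-s}.
$$
Put $W=P^{2w}-1$. Then $v(\tau-s)\le v(\varphi(s))=v(W_0)\le v(W)$, so $W\chi$ is integral. Since $J!$ is a unit, the polynomial $\sum_{0\le m<J}\binom{\chi}{m}W^m$ is integral. Its value at $a$ is $(1+W)^t=P^{2wt}$. This proves (4).
\end{proof}

\section{Distinct class numbers}

\subsection{Lower bound for $\mathcal N(H)$}

We prove

\begin{Prop}\label{divisible}
There is $\delta>0$ with the following property. Let $Y$ be sufficiently large, and let $\ell_1,\dots,\ell_k$ be distinct primes in $(Y,2Y]$, where $1\le k\le Y^\delta$. Then there is a CM field $K$ containing $i$ such that
$$
\ell_1\cdots\ell_k\mid h_K,\qquad\log|D_K|\le Y^{1/2}.
$$
\end{Prop}

We first deduce Theorem \ref{main}. By Minkowski's bound, every ideal class contains an integral ideal of norm $\le|D_K|^{1/2}$, and $[K:\Q]\ll\log|D_K|$. Hence
$$
h_K\le|D_K|\,\zeta_K(2)\le|D_K|\,\zeta(2)^{[K:\Q]}\le|D_K|^C
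$$
for an absolute constant $C$. Take $Y=(C^{-1}\log H)^2$ and $k=\lfloor Y^\delta\rfloor$. Let $m_1\gg Y/\log Y$ be the number of primes in $(Y,2Y]$. By Proposition \ref{divisible}, each of the $\binom{m_1}{k}$ products of $k$ of these primes divides a class number $h_K\le H$. An integer up to $H$ has at most $m_2=\lfloor\log H\rfloor$ prime factors in $(Y,2Y]$, so it is divisible by at most $\binom{m_2}{k}$ of the products. Therefore the number of distinct class numbers obtained is at least
$$
\binom{m_1}{k}\Big/\binom{m_2}{k}\ge\Big(\frac{m_1}{m_2}\Big)^k\ge e^k\ge\exp\big((\log H)^\delta\big).
$$
This gives Theorem \ref{main} with $c=\delta$.

\subsection{CM fields with class numbers divisible by many primes}

We keep the notation of Section 3, and take $P,D,d,w,\tau,\Phi$ from Proposition \ref{base}. Let
$$
F=\Q(\tau),\qquad\cA=\cA_\tau,\qquad R=\lceil Y^{1/8}\rceil.
$$
By Proposition \ref{base}(1), (\ref{difference}) and Remark \ref{sep}, every $\sigma\cA$ is $(R,\eta)$-separated with $\eta^{-1}=X^{O(1)}$. Since $\Z[D\tau]\subset\cO_F$, we may take $\log\Theta=X^{O(1)}$. Put
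$$
\Lambda=2wJ\log P+r\log2R+1,\qquad N=\lceil100r\Lambda/\eta\rceil,\qquad n=4r^2dNR.
$$
Choose an integer $M_1=X^{O(1)}$ such that
\begin{equation}\label{M1}
M_1\ge wJ,\qquad P^{M_1}\ge4RD\Theta L^2e^{N+yn/R},
\end{equation}
and let $Z=10rnM_1$. Then $n/R$ and $Z/R$ are $X^{O(1)}$.

We need the following lemma in order to choose the multiplicities of the roots at the primes over $P$. The use of Siegel's lemma in its proof is modeled on an argument of Konyagin \cite{Ko}.

\begin{Lem}\label{numerators}
There are an integer $\mu\in(Z,2Z]$ and positive integers $\varepsilon_{j,t}$, $1\le j\le k$, $0\le t<J$, such that for each $j$, $\sum_t\varepsilon_{j,t}=JR$ and $\ell_j$ divides
$$
E_j=\Pi\cdot\Big(2w+\sum_{t=0}^{J-1}\frac{\varepsilon_{j,t}}{\mu+t}\Big),\qquad\text{where }\Pi=\prod_{t=0}^{J-1}(\mu+t).
$$
\end{Lem}

\begin{proof}
Let $\gamma\in\Z[z]$ have degree $\le J-2=24$. By partial fractions,
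$$
\frac{J!\,\gamma(z)}{\prod_t(z+t)}=\sum_t\frac{\varepsilon_t'}{z+t},\qquad\varepsilon_t'\in\Z,\quad\sum_t\varepsilon_t'=0.
$$
There is an absolute $c_1>0$ such that $|\varepsilon_t'|<R$ whenever the coefficients of $\gamma$ are at most $c_1R$ in absolute value. If we take $\varepsilon_{j,t}=R+\varepsilon_t'$, then $E_j$ is $J!\,\gamma(\mu)$ plus an integer independent of $\gamma$. So it suffices to find $\mu$ such that these values $\gamma(\mu)$ cover all residues modulo each $\ell_j$.

Put $Z_0=Z/R$. Suppose that $\mu\in(Z,2Z]$ fails for $\ell=\ell_j$. Then the lattice of those $\gamma\in\Z^{25}$ with $\gamma(\mu)\equiv0\bmod\ell$ has covering radius $\gg R$. By the transference theorem \cite[Chapter XI]{Ca}, the product of the covering radius of a lattice and the first minimum of its dual is bounded in terms of the dimension. Here the dual lattice is $\Z^{25}+\Z\,\ell^{-1}(1,\mu,\dots,\mu^{24})$. Hence there are integers $x_0,\dots,x_{24}$ with
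$$
x_m\equiv x_0\mu^m\bmod\ell,\qquad x_m\ll\ell/R,\qquad\ell\nmid x_0.
$$
The numbers $s_m=(\mu x_m-x_{m+1})/\ell$, $0\le m\le23$, are integers of size $O(Z_0)$. By Siegel's lemma, the eight equations
$$
\sum_{m=0}^{16}\beta_ms_{m+l}=0\qquad(0\le l\le7)
$$
have a nonzero integer solution with $\beta_m\ll Z_0$. Put $z_l=\sum_m\beta_mx_{m+l}$ for $0\le l\le8$. The equations say that $z_{l+1}=\mu z_l$. Since $\mu>Z_0R$ and $\ell\le2R^8$,
$$
|z_0|=\mu^{-8}|z_8|\ll(Z_0R)^{-8}Z_0\ell/R\ll1/R.
$$
Hence $z_0=0$, and $\sum_m\beta_m\mu^m\equiv0\bmod\ell$.

There are $O(Z_0^{17})$ possible vectors $(\beta_m)$. Each of them is nonzero modulo $\ell$, and so it allows at most $16$ values of $\mu$, because $Z<\ell$. Therefore only $O(kZ_0^{17})=X^{O(1)}$ values of $\mu$ fail for some $\ell_j$. This is less than $Z$.
\end{proof}

Now we construct $K$. Let $M=JR+2w\mu$, so that $M\ge20rnM_1$. For $a=y(j\pm i)+t\tau\in\cA$, put
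$$
V_a=P^{M+2wt},\qquad n_a=d\,\varepsilon_{j,t}.
$$
Let $B=\prod_a(x-a)^{n_a}\in F[x]$. It has degree $rdR\le n$. Let $g\in F[x]$ be the polynomial of degree $<\deg B$ with $g\equiv V_a\bmod(x-a)^{n_a}$ for all $a$. By Remark \ref{Hermite} and Proposition \ref{base}(2), for $v\mid P$ we have
\begin{equation}\label{gsmall}
v(g)\ge(M-n)v(P)\ge\tfrac12Mv(P).
\end{equation}
Here we used that $J!$ is a unit at $v$, since the difference $2yi$ of two points of $\cB$ is one. The remainder of $g+B$ modulo $A$ is $P^M\Phi$. So $(g+B-P^M\Phi)/A$ is a polynomial which is integral at the primes over $P$.

For each $j$, choose a prime $\mathfrak l_j$ of $F$ over $\ell_j$ and a uniformizer $\varpi_j\in\cO_F$ at $\mathfrak l_j$. The integers $D,P,L$ are pairwise coprime. Hence there is $q\in D^n\cO_F[x]$ of degree $\le n-r$ with
$$
q\equiv\frac{g+B-P^M\Phi}{A}\bmod P^M,\qquad q\equiv\varpi_jx^{n-r}\bmod\mathfrak l_j^2\quad(1\le j\le k).
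$$
We apply Proposition \ref{patch} with
$$
f_0=P^M\Phi+Aq,\qquad T=P^M(R+y)^{-n},\qquad Q_m=L^2D^mP^{M-mM_1}.
$$
If $\sigma a=x+iy$, then
$$
\log\frac{V_a}{T|\sigma a+iR|^n}=2wt\log P-\frac n2\log\Big(1+\frac{x^2}{(R+y)^2}\Big),
$$
and $nx^2/R^2=X^{O(1)}/R\le1$. So (\ref{values}) holds. By (\ref{M1}),
$$
\Theta Q_m(4R)^m\le P^Me^{-N-yn/R}\le e^{-N}TR^n,
$$
which is (\ref{moduli}). Let $f$ be the resulting polynomial, and let $\theta$ be a root of $f$. Then $F(\theta)$ is totally real, and $K=F(\theta,i)$ is a CM field.

Write $a_{j,t}=y(j+i)+t\tau$ and $c_{j,t}=\varepsilon_{j,t}\Pi/(\mu+t)$, so that $\sum_tc_{j,t}=E_j-2w\Pi$. Define
$$
\alpha_j=\prod_{t=0}^{J-1}\left(\frac{\theta-a_{j,t}}{\theta-\overline{a_{j,t}}}\right)^{c_{j,t}}\in K^\times.
$$

\begin{Prop}\label{alpha}
We have $f\in\cO_F[x]$, and for each $j$,
\begin{enumerate}
\item $v(\alpha_j)\in\{0,\pm E_jv(\tau)\}$ for every $v$;
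\item $\alpha_j$ is not an $\ell_j$-th power in $K$.
\end{enumerate}
\end{Prop}

\begin{proof}
First, suppose $v\nmid P$. We have $\|A\|_v=\rho_v^r$, $\|p_m\|_v=\rho_v^m$ and $|D|_v\rho_v\le1$. So Proposition \ref{base}(4) gives $\|f\|_v\le1$. In particular, $f$ is integral at $v$. If $a\in\cA$ and $|x-a|_v<\rho_v$, then $|f(x)-f(a)|_v<1=|f(a)|_v$, so $f(x)\ne0$. Hence $|\theta-a|_v=\max(|\theta|_v,\rho_v)$ for all $a\in\cA$, and $v(\alpha_j)=0$.

Next, suppose $v\mid P$, and normalize $v$ by $v(P)=1$. Then $v(\tau)=1/d$. We have
\begin{equation}\label{local}
f=g+B+\mathcal E,\qquad\mathcal E=P^MAq_1+\sum_{m=r}^nQ_m\omega_mp_m,
\end{equation}
where $q_1$ is integral at $v$. So $v(\mathcal E)\ge M-nM_1\ge M/2$, and $f$ is integral at $v$. If $\theta$ is not integral, or if it is congruent to no point of $\cB$, then all $v(\theta-a)$ are equal, and $v(\alpha_j)=0$.

Assume now that $\theta\equiv b=y(j'\pm i)$. By (\ref{gsmall}) and (\ref{local}), $v(B(\theta))\ge M/2$. Hence some $a=b+t\tau$ satisfies
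$$
v(\theta-a)\ge\frac M{2n}\ge10rM_1>\frac1d.
$$
It follows that $v(\theta-a')=1/d$ for the other points $a'=b+t'\tau$, and $v(\theta-a')=0$ for the remaining points of $\cA$. Also
$$
v(p_m(\theta))\ge10rM_1\lfloor m/r\rfloor\ge5mM_1\qquad(m\ge r).
$$
Therefore $v(\mathcal E(\theta))\ge M+4M_1>v(V_a)$. Furthermore, by (\ref{gsmall}),
$$
v\left(\frac{B(\theta)}{(\theta-a)^{n_a}}\right)=JR-\varepsilon_{j',t}<\frac M2\le v\left(\frac{g(\theta)-V_a}{(\theta-a)^{n_a}}\right).
$$
So in the equation $B(\theta)+(g(\theta)-V_a)=-V_a-\mathcal E(\theta)$, the left side has valuation $v(B(\theta))$, and the right side has valuation $v(V_a)$. That is,
$$
d\,\varepsilon_{j',t}\,v(\theta-a)+JR-\varepsilon_{j',t}=M+2wt.
$$
Since $M=JR+2w\mu$, we get
$$
v(\theta-a)=\frac1d\left(1+\frac{2w(\mu+t)}{\varepsilon_{j',t}}\right).
$$
Hence $v(\alpha_j)=0$ for $j\ne j'$, and
$$
v(\alpha_{j'})=\pm\frac1d\Big(\sum_{t'}c_{j',t'}+2w\Pi\Big)=\pm E_{j'}v(\tau).
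$$
This proves (1), and also that $f\in\cO_F[x]$.

For (2), note that $P^2\equiv1\bmod\ell_j$. So $\Phi\equiv1\bmod\mathfrak l_j$ by Proposition \ref{base}(3). Hence $f$ is congruent modulo $\mathfrak l_j$ to the unit $P^M$, and its leading coefficient is congruent to $\varpi_j$ modulo $\mathfrak l_j^2$. Thus $x^nf(1/x)$ is an Eisenstein polynomial at $\mathfrak l_j$. Since $K/F(\theta)$ is unramified at odd primes, $1/\theta$ is a uniformizer at a prime $\mathfrak L$ of $K$ over $\mathfrak l_j$. We have
$$
\alpha_j\equiv1-\frac{2yi}{\theta}\sum_tc_{j,t}\equiv1+\frac{4yiw\Pi}{\theta}\bmod\mathfrak L^2,
$$
because $\ell_j\mid E_j$. The prime factors of $4yw\Pi$ are less than $Y$. So $\alpha_j-1$ lies in $\mathfrak L$ but not in $\mathfrak L^2$, locally at $\mathfrak L$. If $\alpha_j=\beta^{\ell_j}$, then $\beta\equiv1\bmod\mathfrak L$, as the residue characteristic is $\ell_j$. Then $\beta^{\ell_j}\equiv1\bmod\mathfrak L^2$, which is a contradiction.
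\end{proof}

We can now finish the proof. We have $[K:\Q]\le2dn=RX^{O(1)}<Y-1$. Since $\tau\in K$ and $\ell_j\mid E_j$, Proposition \ref{alpha}(1) shows that $(\alpha_j)=\mathfrak a_j^{\ell_j}$ for a fractional ideal $\mathfrak a_j$ of $K$. Suppose $\mathfrak a_j=(\beta)$. Then $\alpha_j=\epsilon\beta^{\ell_j}$ for a unit $\epsilon$. Since $\overline{\alpha_j}=\alpha_j^{-1}$,
$$
\alpha_j^2=(\epsilon/\bar\epsilon)\,(\beta/\bar\beta)^{\ell_j}.
$$
As $K$ is a CM field, $\epsilon/\bar\epsilon$ is a root of unity by Kronecker's theorem. Its order is prime to $\ell_j$ because $[K:\Q]<\ell_j-1$. So $\alpha_j^2$, and hence $\alpha_j$, is an $\ell_j$-th power, contrary to Proposition \ref{alpha}(2). Therefore the class of $\mathfrak a_j$ has order $\ell_j$, and $\ell_1\cdots\ell_k\mid h_K$.

Finally, let $D'$ be the leading coefficient of $f$. Then $K$ is generated by the algebraic integers $i$, $D\tau$ and $D'\theta$. The conjugates of $D'\theta$ are at most $9nRP^M$ in absolute value, and $M\log P=RX^{O(1)}$. So the conjugates of all three generators are bounded by $\exp(RX^{O(1)})$. Some of the monomials in them of degree $\le d+n$ form a $\Q$-basis of $K$. The discriminant of this basis is a nonzero multiple of $D_K$. Hence, by Hadamard's inequality,
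$$
\log|D_K|\le[K:\Q]\,(d+n)\,RX^{O(1)}=R^3X^{O(1)}\le Y^{1/2}.
$$
This proves Proposition \ref{divisible}.

\end{document}
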